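\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[subsection]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Corol}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}

\title[Kerov's polynomials for the unitary groups]{Positivity of Kerov's character polynomials\\ for the unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F\'eray proved that Kerov's polynomials, which express characters of symmetric groups through free cumulants, have non-negative integer coefficients. We show that his theorem is the constant term of a positivity theorem for $U(N)$. We write the Taylor coefficients of degree $k\le N$ of the logarithm of a character in the free cumulants of the Perelomov--Popov measure. Apart from an explicit linear term, every coefficient is a power series in $1/N$ with non-negative integer coefficients, and we determine which ones are non-zero.

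The result extends to Jack polynomials. It also gives a positivity property, in every genus, of the Harish-Chandra--Itzykson--Zuber integral.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

\subsubsection{Kerov's polynomials}
For $\mu\vdash k$ and $\lambda\vdash n$, put
$$\Sigma_\mu(\lambda)=n(n-1)\cdots(n-k+1)\,\chi^\lambda(\sigma)/\chi^\lambda(Id),$$
where $\sigma\in S(n)$ has type $\mu\cup1^{n-k}$. This is taken to be $0$ if $k>n$. With the usual notation $p_\mu$, $z_\mu$, $l(\mu)$, define $\Sigma'_\mu$ by
\begin{equation}\label{defsym}
\log\sum_\mu\Sigma_\mu(\lambda)\frac{p_\mu}{z_\mu}=\sum_{\mu\ne\emptyset}(-1)^{l(\mu)-1}\Sigma'_\mu(\lambda)\frac{p_\mu}{z_\mu}.
\end{equation}
By work of Kerov and Biane \cite{Bi2}, $\Sigma'_\mu$ is a polynomial $K'_\mu$ in the free cumulants of the transition measure of $\lambda$. F\'eray \cite{Fe} proved that \emph{the coefficients of $K'_\mu$ are non-negative integers}. The case $l(\mu)=1$ had been conjectured by Kerov.

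\subsubsection{Later developments}
Do\l\k{e}ga, F\'eray and \'Sniady \cite{DFS} identified these coefficients with numbers of factorizations of permutations. Finer positivity properties for one cycle were proposed in \cite{GR,La1}, and Koshida \cite{Ko} treated Boolean cumulants. Lassalle \cite{La2} conjectured a version for Jack characters. Its polynomiality and integrality parts are proved in \cite{DF} and \cite{BD}.

\subsubsection{Unitary groups}
Free cumulants also govern large representations of $U(N)$, as shown by Biane \cite{Bi1} and by Bufetov and Gorin \cite{BG}. The same holds for the Harish-Chandra--Itzykson--Zuber (HCIZ) integral \cite{Co,ZZ}, whose expansion in $1/N$ is studied in \cite{GGN,LZ}.

In this article we prove that Kerov positivity holds exactly, at each finite $N$. F\'eray's theorem is recovered as $N\to\infty$, and is not used in the proof.

\subsection{Normalized characters of $U(N)$}
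The irreducible characters $s_\lambda$ of $U(N)$ are indexed by signatures, that is, by integer sequences $\lambda_1\ge\dots\ge\lambda_N$. We expand them at the identity:
\begin{equation}\label{defU}
\log\frac{s_\lambda(1+Nx_1,\dots,1+Nx_N)}{s_\lambda(1,\dots,1)}=\sum_{\mu\ne\emptyset}(-1)^{l(\mu)-1}\Sigma'_\mu(\lambda;N)\frac{p_\mu(x)}{z_\mu}.
\end{equation}
This determines $\Sigma'_\mu(\lambda;N)$ for $|\mu|\le N$, the range in which the $p_\mu(x)$ are linearly independent.

\subsection{The Perelomov--Popov measure}
This probability measure \cite{PP,BG} gives the mass $\dim(\lambda+e_i)/(N\dim\lambda)$ to the point $\lambda_i-i+1$. Its Cauchy transform is
$$G(w)=\sum_{n\ge0}\frac{m_n}{w^{n+1}}=\frac1N\left(\prod_{i=1}^N\Big(1+\frac1{w-\lambda_i+i-1}\Big)-1\right).$$
Its free cumulants $R_j$ are defined by
\begin{equation}\label{defR}
1+G\,\rho(G)=wG,\qquad\rho(y)=\sum_{j\ge1}R_jy^{j-1}.
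\end{equation}
The functions $R_1,\dots,R_N$ of $\lambda$ are algebraically independent, because they are triangular in the power sums of the $\lambda_i-i$. The \emph{weight} of a monomial $R_{j_1}\cdots R_{j_t}$ is $j_1+\dots+j_t$.

\subsection{Kerov's polynomials for $U(N)$}
The one-part coefficients in (\ref{defU}) contain the linear term
$$L_k=\sum_{j=1}^k(-1)^{k-j}N^{k+1-j}R_j,$$
which corresponds to the leading asymptotics in \cite{BG}. Put $L_\mu=L_k$ if $\mu=(k)$, and $L_\mu=0$ if $l(\mu)\ge2$. Our main result says that everything else is positive.

\begin{Th}\label{main}
Let $\mu\vdash k$. There is a polynomial $Q_\mu$ in $R_2,\dots,R_k$, with coefficients in $\mathbb Q(N)$, such that
$$\Sigma'_\mu(\lambda;N)=L_\mu+Q_\mu(R_2,\dots,R_k)$$
for every $N\ge k$ and every signature $\lambda$. It has the following properties.
\begin{enumerate}
\item Each coefficient of $Q_\mu$ is a power series in $1/N$ with non-negative integer coefficients, and converges for $N>k-1$.
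\item For $N\ge k$, every monomial in $R_2,\dots,R_k$ of weight between $2$ and $k$ has a strictly positive coefficient. No other monomial occurs.
\item The constant term of $Q_\mu$ in $1/N$ is $K'_k-R_{k+1}$ if $\mu=(k)$, and $K'_\mu$ if $l(\mu)\ge2$.
\end{enumerate}
\end{Th}

Parts (1) and (3) contain F\'eray's theorem for every $\mu$. Here are the first cases, with $A=1/N$, $D_2=1-A^2$ and $D_3=(1-A^2)(1-4A^2)$:
\begin{gather*}
Q_{2}=\frac{AR_2}{D_2},\qquad Q_{1,1}=\frac{R_2}{D_2},\qquad Q_{3}=\frac{(1+4A^2)R_2+(5A-4A^3)R_3}{D_3},\\
Q_{2,1}=\frac{2R_3+4AR_2}{D_3},\qquad Q_{1,1,1}=\frac{2R_2+4AR_3}{D_3}.
\end{gather*}

\subsubsection{Exponential coordinates}
On the Lie algebra, the linear term becomes positive too.

\begin{Corol}\label{corexp}
For $|\mu|\le N$, the coefficient of $(-1)^{l(\mu)-1}p_\mu(X)$ in
$$\log\big(s_\lambda(e^{X_1},\dots,e^{X_N})/\dim\lambda\big)$$
is a polynomial in $R_1,\dots,R_{|\mu|}$ with non-negative coefficients.
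\end{Corol}

\subsubsection{Terms of highest weight}
Let $a,b$ be Hermitian $N\times N$ matrices. Let $R_j(a)$ be the free cumulants of the empirical spectral measure of $a$, and put $\hat p_\mu(b)=\prod_i\frac1N\Tr b^{\mu_i}$.

\begin{Corol}\label{corhciz}
There are polynomials $H_{\mu,g}$, independent of $N$, homogeneous of weight $|\mu|$ and with non-negative integer coefficients, such that
$$\frac1{N^2}\log\int_{U(N)}e^{N\Tr(aWbW^*)}dW=\sum_{\mu\ne\emptyset}(-1)^{l(\mu)-1}\frac{\hat p_\mu(b)}{z_\mu}\sum_{g\ge0}\frac{H_{\mu,g}\big(R_1(a),R_2(a),\dots\big)}{N^{2g}}$$
in every degree at most $N$ in $b$.
\end{Corol}

The restriction on the degree cannot simply be dropped: see paragraph \ref{range}. Unlike \cite{Fe,DFS}, we obtain the coefficients from a subtraction-free recursion, and we do not interpret them as numbers of maps.

\subsection{Generalization to Jack polynomials}\label{jack}
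Let $P_\lambda$ be the Jack polynomial with parameter $\theta>0$, which is $1/\alpha$ in Macdonald's notation. The case $\theta=1$ gives $s_\lambda$. From now on we put
\begin{equation}\label{spec}
\alpha=\theta,\qquad\beta=\theta-1,\qquad A=1/(N\theta).
\end{equation}
Define $\Sigma'_\mu(\lambda;N)$ by the right side of (\ref{defU}), with the left side replaced by $\log F$, where
$$F=P_\lambda(1+x_1/A,\dots,1+x_N/A)\big/P_\lambda(1,\dots,1).$$
Define $m_n$ and $R_j$ as before, starting from
$$G(w)=A\left(\prod_{i=1}^N\Big(1+\frac\theta{w-\lambda_i+\theta(i-1)}\Big)-1\right).$$
Finally, let $L_k$ be the coefficient of $y^{k-1}$ in $\rho(y)/(A+y)$. For $\theta=1$ these are the previous definitions.

When $\lambda$ is a fixed partition, we may treat $N$ as an indeterminate. For $F$, write $P_\lambda$ in power sums and use
\begin{equation}\label{shift}
p_j(1+x/A)=N+\sum_{i=1}^j\binom jiA^{-i}p_i(x).
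\end{equation}
For $G$, the factors with $i>l=l(\lambda)$ telescope, so that
\begin{equation}\label{GG}
G=(1+Aw)\,G_\lambda-A,\qquad G_\lambda(w)=\frac1{w+\theta l}\prod_{i=1}^l\frac{w-\lambda_i+\theta i}{w-\lambda_i+\theta(i-1)}.
\end{equation}
Here $G_\lambda$ is the Cauchy transform of Kerov's (anisotropic) transition measure.

\begin{Th}\label{thjack}
Let $\mu\vdash k$. There is a polynomial $Q_\mu$ in $R_2,\dots,R_k$, whose coefficients are rational functions of three indeterminates $\alpha,\beta,A$ and belong to $\N[\alpha,\beta][[A]]$, with the following property. For every $\theta>0$ and every partition $\lambda$, the substitution (\ref{spec}) gives
\begin{equation}\label{eqmain}
\Sigma'_\mu(\lambda;N)=L_\mu+Q_\mu(R_2,\dots,R_k)
\end{equation}
as rational functions of $N$.

If $\theta\ge1$, the series converge for $N>k-1$. In that case (\ref{eqmain}) holds for every integer $N\ge k$ and every signature, and so does part (2) of Theorem \ref{main}.
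\end{Th}

The constant term in $A$ gives the positivity predicted by Lassalle (Remark \ref{remlas}).

\subsection{Organization of the article}
Section \ref{sect2} characterizes $\log F$ by a family of moment equations. Section \ref{sect3} constructs a positive series through a first-passage decomposition. In section \ref{sect4} we check that this series solves the moment equations, which proves Theorem \ref{thjack}. Section \ref{sect5} deals with particular coefficients and completes the proofs of Theorem \ref{main} and its corollaries.

\section{Operators and moments}\label{sect2}

\subsection{Dunkl operators}
In this paragraph $N\ge l(\lambda)$ is an integer. On polynomials in $t_1,\dots,t_N$, let $s_{ij}$ exchange $t_i$ and $t_j$, write $s_i=s_{i,i+1}$, and put
$$T_i=\frac\partial{\partial t_i}+\theta\sum_{j\ne i}\frac{1-s_{ij}}{t_i-t_j},\qquad U_i=T_i\,t_i-\theta(N-1)-1,\qquad\xi_i=U_i-\theta\sum_{j<i}s_{ij}.$$
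We use the following classical facts \cite[Chapter 12]{DX}.
\begin{itemize}
\item The $\xi_i$ commute with each other.
\item One has $s_i\xi_i=\xi_{i+1}s_i+\theta$, and $s_i$ commutes with $\xi_j$ for $j\ne i,i+1$.
\item A symmetric polynomial in the $\xi_i$ multiplies $P_\lambda$ by its value at the point $\big(\lambda_i-\theta(i-1)\big)_{1\le i\le N}$.
\end{itemize}
The next statement is known (compare \cite{NS,SV}). We prove it to fix the conventions.

\begin{Prop}\label{propdunkl}
For every $n\ge0$, one has $\frac1N\sum_iU_i^nP_\lambda=m_nP_\lambda$.
\end{Prop}

\begin{proof}
Let $r_i=(w-\xi_i)^{-1}$, expanded in $1/w$. The relation above gives $s_ir_i=r_{i+1}s_i+\theta r_ir_{i+1}$. Since $U_1=\xi_1$ and $U_{i+1}=s_iU_is_i$, induction on $i$ shows that
$$(w-U_i)^{-1}P_\lambda=r_i\prod_{j<i}(1+\theta r_j)\,P_\lambda.$$
The sum over $i$ telescopes to $\theta^{-1}\big(\prod_i(1+\theta r_i)-1\big)P_\lambda=NG(w)P_\lambda$.
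\end{proof}

\subsection{From finitely many variables to power sums}
Now $\lambda$ is a fixed partition, $N$ is an indeterminate and $\K=\mathbb R(N)$. Let $V=\K[y,q_1,q_2,\dots]$, graded by $\deg y=1$ and $\deg q_j=j$. Denote by $V_n$ its component of degree $n$ and by $\widehat V$ its completion. We view $F$ as an element of $V$ by setting $q_j=-\theta p_j(x)$.

The symbol $[f]_{y\ge0}$ denotes the terms of $f$ whose exponent of $y$ is non-negative, and similar symbols have the obvious meaning. Let $\delta$ be the derivation with
$$\delta y=\beta,\qquad\delta q_j=\alpha jy^{j-1}.$$
Let $\tr$ be the $\K[q]$-linear map with $\tr1=1$ and $\tr y^n=-Aq_n$ for $n\ge1$. Put
\begin{align*}
\cN f&=y\,\delta f+\sum_{j\ge1}q_j[y^{-j}f]_{y\ge0},\\
Tf&=A^{-1}[y^{-1}f]_{y\ge0}-\sum_{j\ge1}q_j[y^{-j-1}f]_{y\ge0}-\delta f,\qquad U=AT-\cN.
\end{align*}
Up to normalization, $\cN$ is the Lax operator of Nazarov and Sklyanin \cite{NS}, which is also used in \cite{BD}. The operator $T$ is the Dunkl operator at infinity of Sergeev and Veselov \cite{SV}.

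The maps $\cN$ and $\tr$ preserve the degree, and $T$ lowers it by one. Checking on monomials, we get
\begin{equation}\label{idT}
Ay\,Tf=f-A\cN f-\tr f,\qquad T(yf)=(A^{-1}-\beta)f-\cN f.
\end{equation}

\begin{Prop}\label{propmom}
The series $c=-(A+y)\,\delta\log F$ satisfies
\begin{equation}\label{mom}
\tr\big((U+c)^n\,1\big)=m_n\qquad\text{for all }n\ge0.
\end{equation}
\end{Prop}

\begin{proof}
Specialize $N$ to a large integer, and substitute $y=x_1$, $q_j=-\theta p_j(x)$ and $t_i=1+x_i/A$. Let $T_1^x$ be the Dunkl operator in the variables $x$. For symmetric $g$, and with $p_0=N$,
$$T_1^x(gx_1^n)=x_1^n\frac{\partial g}{\partial x_1}+g\Big((1-\theta)nx_1^{n-1}+\theta\sum_{j=0}^{n-1}p_j(x)x_1^{n-1-j}\Big).$$
So $T$ becomes $T_1^x$. We have $T_1t_1=T_1^x(A+x_1)$ and $A^{-1}-\beta=\theta(N-1)+1$. By (\ref{idT}), $U$ therefore becomes $U_1$. Moreover $\tr$ becomes $\frac1N\sum_is_{1i}$, where $s_{11}=1$.

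By Proposition \ref{propdunkl}, the element $\tr(U^nF)-m_nF$ of $\K[q]$ vanishes under this substitution for all large $N$. Its degree is bounded, so it is zero.

Apart from the term $-(A+y)\delta$, the operator $U$ is $\K[q]$-linear. Hence $F^{-1}UF=U+c$ on $\widehat V$, and (\ref{mom}) follows.
\end{proof}

\begin{Lem}\label{lemuniq}
At most one series $c\in\widehat V$ satisfies (\ref{mom}).
\end{Lem}

\begin{proof}
Suppose that $c\ne\tilde c$ both do, and let $e\in V_d$ be the lowest non-zero component of $c-\tilde c$. We have
$$(U+c)^{n+1}1-(U+\tilde c)^{n+1}1=\sum_{i=0}^n(U+c)^i\,(c-\tilde c)\,(U+\tilde c)^{n-i}1.$$
The only part of $U+c$ that lowers the degree is $AT$. So for $n\le d$, the component of degree $d-n$ of this sum is $(AT)^ne$. Thus $\tr(T^ne)=0$ for all $n$.

Let $f$ be the last non-zero term of the sequence $e,Te,T^2e,\dots$ Then $Tf=0$ and $\tr f=0$, so $(1-A\cN)f=0$ by (\ref{idT}). This is impossible, because the determinant of $1-A\cN$ on each $V_n$ is a polynomial in $A$ with constant term $1$.
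\end{proof}

\section{First-passage decomposition}\label{sect3}
In this section $\alpha,\beta,A,R_1,R_2,\dots$ and a new variable $u$ are independent indeterminates. Let $\Delta_n$ be the determinant of $1-A\cN$ on $V_n$, and
$$\mathcal O=\Z[\alpha,\beta,A][\Delta_1^{-1},\Delta_2^{-1},\dots]\subset\Z[\alpha,\beta][[A]].$$
A \emph{series} is a sum $f=\sum_{n\ge0}f^{(n)}$, where $f^{(n)}$ is homogeneous of degree $n$ in $y,q$, with coefficients in $\mathcal O[u,R_1,R_2,\dots]$. It is \emph{positive} if all its coefficients are non-negative once it is expanded in $A$. The operators $\delta$, $\cN$ and $(1-A\cN)^{-1}=\sum_eA^e\cN^e$ preserve positivity.

\subsection{Elementary decomposition}
The following identity is the algebraic form of a standard device of renewal theory: a sequence of steps is cut when its sum first reaches $j$.

\begin{Lem}\label{lemfp}
Let $\eta$ be a series with $\eta^{(0)}=0$, and $\Phi=1/(1-\eta)$. Let $v$ be $y$ or $u$. For $j\ge1$,
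$$\Phi^{-1}[v^{-j}\Phi]_{v\ge0}=\big[v^{-j}\,\eta\,[\Phi]_{v<j}\big]_{v\ge0}.$$
\end{Lem}

\begin{proof}
We have $(1-\eta)[\Phi]_{v\ge j}=1-[\Phi]_{v<j}+\eta[\Phi]_{v<j}$. The left side is divisible by $v^j$. Keep only the exponents at least $j$ on the right, and divide by $v^j$.
\end{proof}

\subsection{A positive recursion}

\begin{Prop}\label{propzeta}
There is a unique series $\zeta$ with $\zeta^{(0)}=0$ such that, with
$$\eta=yu+(A+y)\zeta,\qquad\Phi=1/(1-\eta),$$
one has
\begin{equation}\label{rec}
\zeta=\Phi\,y\,\delta\eta+\sum_{j\ge1}q_j\big[y^{-j}\eta\,[\Phi]_{y<j}\big]_{y\ge0}+y\sum_{j\ge1}R_{j+1}\big[u^{-j}\zeta\,[\Phi]_{u<j}\big]_{u>0}.
\end{equation}
It is positive, divisible by $u$ and independent of $R_1$. The denominators of $\zeta^{(n)}$ involve only $\Delta_1,\dots,\Delta_n$.
\end{Prop}

\begin{proof}
Look at the component of degree $n\ge1$ of the right side. In the first two terms, the constant term $1$ of $\Phi$ contributes $\cN\eta^{(n)}$, where
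$$\eta^{(n)}=A\zeta^{(n)}+y\zeta^{(n-1)}+\mathbf 1_{n=1}\,yu.$$
Since $\eta$ and $\Phi-1$ have no constant term, the other contributions of these two terms involve only $\zeta^{(1)},\dots,\zeta^{(n-1)}$. So does the third term, because of its factor $y$. All sums over $j$ are finite in a given degree. Thus (\ref{rec}) is equivalent to
\begin{equation}\label{recn}
(1-A\cN)\,\zeta^{(n)}=S_n\qquad(n\ge1),
\end{equation}
where $S_n$ is built from $\zeta^{(1)},\dots,\zeta^{(n-1)}$ by sums, products, truncations and $\delta$, without any subtraction. All the claims follow by induction.
\end{proof}

Define a positive series $\Xi$ and an operator $\cX$ by
$$\Xi=\sum_{j\ge1}R_{j+1}\,[u^j]\frac{\zeta\,\Phi}{1-yu},\qquad\cX f=uf+\sum_{j\ge0}R_{j+1}[u^{-j}f]_{u\ge0}.$$
Here $[u^j]$ extracts a coefficient.

\begin{Prop}\label{propE}
With $\tilde c=\rho(y)+(A+y)\,\Xi$, one has
\begin{equation}\label{E}
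\Phi-(A+y)\,\cN\Phi=1+y\,(\cX-\tilde c)\,\Phi.
\end{equation}
\end{Prop}

\begin{proof}
The definition of $\eta$ gives $\Phi=\frac1{1-yu}+(A+y)\frac{\zeta\Phi}{1-yu}$. Hence
$$\tilde c=\sum_{j\ge0}R_{j+1}[u^j]\Phi=[u^0]\cX\Phi.$$
By Lemma \ref{lemfp} with $v=u$,
$$\Phi^{-1}\cX\Phi=u+R_1+\sum_{j\ge1}R_{j+1}\big[u^{-j}\eta\,[\Phi]_{u<j}\big]_{u\ge0}.$$
Since $[u^0]\Phi=1$, the coefficient of $u^0$ in this series is $\tilde c$. The summand $yu$ of $\eta$ contributes no positive power of $u$ to the sum over $j$. Therefore
$$\Phi^{-1}(\cX-\tilde c)\Phi=u+(A+y)\sum_{j\ge1}R_{j+1}\big[u^{-j}\zeta\,[\Phi]_{u<j}\big]_{u>0}.$$
By Lemma \ref{lemfp} with $v=y$, and because $\delta\Phi=\Phi^2\delta\eta$, the first two terms on the right of (\ref{rec}) add up to $\Phi^{-1}\cN\Phi$. So (\ref{rec}) gives
$$y\,\Phi^{-1}(\cX-\tilde c)\Phi+(A+y)\,\Phi^{-1}\cN\Phi=yu+(A+y)\zeta=\eta=1-\Phi^{-1}.$$
Multiplying by $\Phi$ gives (\ref{E}).
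\end{proof}

\subsection{Convergence and support}
The \emph{height} of a monomial $M=u^mR_{j_1}\cdots R_{j_t}$, with all $j_i\ge2$, is $m+j_1+\dots+j_t$.

\begin{Lem}\label{lemsupp}
Only monomials of height at most $n$ occur in $\zeta^{(n)}$ and $\Phi^{(n)}$.

Moreover, make the substitution (\ref{spec}) with $\theta\ge1$ and real $N>n$. Then the power series in $A$ occurring in these components converge. If $M$ is divisible by $u$ and has height at most $n$, then its coefficient in $\zeta^{(n)}$ contains every monomial $y^aq_\nu$ of degree $n$, with a strictly positive coefficient.
\end{Lem}

\begin{proof}
The factors $yu$ and $yR_{j+1}u^{-j}$ in (\ref{rec}) raise both the height and the degree by one, and the other operations do not raise the height. This gives the first claim.

For $\theta\ge1$, the matrix of $\cN$ on $V_n$ has non-negative entries. The entries of the column of $y^aq_\nu$ add up to $\beta a+\alpha|\nu|+a=\theta n$. So its spectral radius is $\theta n$, and $\Delta_1,\dots,\Delta_n$ do not vanish for $|A|<1/(\theta n)$. This proves the convergence.

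This matrix is irreducible, since $\cN$ can replace $q_j$ by $y^j$ and $y^j$ by $q_j$. So all entries of $(1-A\cN)^{-1}$ on $V_n$ are strictly positive. By (\ref{recn}), it remains to see that $M$ occurs in $S_n$. We argue by induction on $n$.
\begin{itemize}
\item If $M=R_{j+1}M'$, then $u^jM'$ has height at most $n-1$. So $M$ occurs in the contribution $yR_{j+1}[u^{-j}\zeta^{(n-1)}]_{u>0}$.
\item If $M=u^m$ with $m<n$, it occurs in the contribution $\cN(y\zeta^{(n-1)})$.
\item If $M=u^n$, it occurs in the term $q_n\,y^{-n}(yu)(yu)^{n-1}$ of the first sum over $j$ in (\ref{rec}).\qedhere
\end{itemize}
\end{proof}

\section{End of the proof of Theorem \ref{thjack}}\label{sect4}

\subsection{Identification of the solution}
Fix $\theta>0$ and a partition $\lambda$. Make the substitution (\ref{spec}), and let the $R_j\in\K$ be the free cumulants attached to $\lambda$. This is allowed because the $\Delta_n$ remain non-zero in $\K$.

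Setting $y=0$ in (\ref{idT}) shows that $\tr f$ is the value of $f-A\cN f$ at $y=0$. So (\ref{E}) at $y=0$ says that $\tr\Phi=1$. By (\ref{idT}) again, the left side of (\ref{E}) equals $yU\Phi+\tr\Phi$. Hence
$$(U+\tilde c)\,\Phi=\cX\Phi.$$
The operator $\cX$ acts only on $u$, so it commutes with $U+\tilde c$ and with $\tr$. Thus $\tr\big((U+\tilde c)^n\Phi\big)=\cX^n1$. Taking the coefficient of $u^0$, we get
$$\tr\big((U+\tilde c)^n1\big)=[u^0]\cX^n1.$$
The right side counts paths of length $n$ in $\N$ from $0$ to $0$, with steps $+1$ of weight $1$ and steps $-j\le0$ of weight $R_{j+1}$. It equals $m_n$ by the moment--cumulant formula; this is Voiculescu's operator model for free cumulants \cite{NiS}.

So $\tilde c$ satisfies (\ref{mom}). Proposition \ref{propmom} and Lemma \ref{lemuniq} give $c=\tilde c$, that is,
\begin{equation}\label{key}
-\delta\log F=\frac{\rho(y)}{A+y}+\Xi.
\end{equation}

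\subsection{Extraction of the coefficients}
In the variables $q_j$, we have
$$\log F=-\sum_{\mu\ne\emptyset}\Sigma'_\mu(\lambda;N)\,\theta^{-l(\mu)}q_\mu/z_\mu.$$
Write $\mu=(r)\cup\nu$ with $r=\mu_1$. The coefficient of $y^{r-1}q_\nu$ in $-\delta\log F$ is then $\Sigma'_\mu(\lambda;N)\,\theta^{-l(\nu)}/z_\nu$. So (\ref{key}) gives (\ref{eqmain}), with
\begin{equation}\label{defQ}
Q_\mu=\alpha^{l(\nu)}z_\nu\,[y^{r-1}q_\nu]\,\Xi.
\end{equation}
The coefficients of $Q_\mu$ lie in $\mathcal O\cap\N[\alpha,\beta][[A]]$ by Proposition \ref{propzeta}.

Formula (\ref{defQ}) involves only $\Xi^{(k-1)}$. By Lemma \ref{lemsupp}, its monomials in the $R_j$ have weight between $2$ and $k$.

Now let $\theta\ge1$ and $N>k-1$. The same lemma gives the convergence. Any monomial $R_{j+1}M'$ in $R_2,R_3,\dots$ of weight at most $k$ has a strictly positive coefficient in $Q_\mu$, because $u^jM'$ has height at most $k-1$ and $\Xi$ contains $R_{j+1}[u^j]\zeta$.

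Both sides of (\ref{eqmain}) are regular at every integer $N\ge\max(k,l(\lambda))$, so the identity holds there. Finally, add an integer $m$ to all $N$ parts of $\lambda$. This adds $m\sum_i\log(1+x_i/A)$ to $\log F$. It also adds $m$ to $R_1$ and leaves the other cumulants fixed. Both sides of (\ref{eqmain}) therefore change by $m(-1)^{k-1}A^{-k}$ if $\mu=(k)$, and do not change otherwise. So the identity extends to all signatures.

This proves Theorem \ref{thjack}. The case $\theta=1$ gives Theorem \ref{main}, except for part (3).\qed

\subsection{Homogeneity}
Introduce a second grading, in which $u$ and $\beta$ have degree $1$, $\alpha$ has degree $2$, $R_j$ has degree $j$, $y$ and $A$ have degree $-1$, and $q_j$ has degree $1-j$. Then $\cN$ has degree $1$. By (\ref{rec}), the series $\eta$, $\zeta$ and $\Xi$ are homogeneous of degrees $0$, $1$ and $2$. By (\ref{defQ}), every monomial $\alpha^a\beta^bA^eR_{j_1}\cdots R_{j_t}$ of $Q_\mu$ satisfies
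\begin{equation}\label{hom}
2a+b-e+j_1+\dots+j_t=k+l(\mu),\qquad a\ge l(\mu)-1.
\end{equation}

\section{Some particular coefficients}\label{sect5}

\subsection{The constant term in $1/N$}
\begin{proof}[Proof of part (3) of Theorem \ref{main}]
Fix a partition $\lambda$ and let $A\to0$. By (\ref{shift}), $A^jp_j(1+x/A)$ tends to $p_j(x)+\mathbf 1_{j=1}/\theta$. For $\theta=1$, the Frobenius formula then shows that $F$ tends to $\sum_\mu\Sigma_\mu(\lambda)p_\mu/z_\mu$. Hence $\Sigma'_\mu(\lambda;N)\to\Sigma'_\mu(\lambda)$.

By (\ref{GG}), each $R_j$ is a polynomial in $A$ whose constant term is the $j$-th free cumulant of the transition measure.

It remains to find the limit of $L_k$. Relation (\ref{defR}) is an identity in $\mathbb R[A][[1/w]]$, so we may substitute $1/w=-A$ in it. By (\ref{GG}), $G$ becomes $-A$ and $wG$ becomes $1$. Thus $\rho(-A)=0$ in $\mathbb R[[A]]$, and
$$L_k=-(-A)^{-k}\sum_{j\le k}R_j(-A)^{j-1}=\sum_{j>k}R_j(-A)^{j-k-1}=R_{k+1}+O(A).$$
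We can now let $A\to0$ in (\ref{eqmain}). The free cumulants of index at least $2$ of the transition measure are algebraically independent, so the limit is an identity of polynomials.
\end{proof}

\begin{Rem}\label{remlas}
For general $\theta$, the same argument shows that $F$ tends to $J_\lambda(1+\theta p_1,\theta^2p_2,\dots)$, where $J_\lambda$ is the multiple of $P_\lambda$ in which $p_1^{|\lambda|}$ has coefficient $1$. So for $\mu$ without parts equal to $1$, the limit of $\theta^{-k}\Sigma'_\mu(\lambda;N)$ is the polynomial $\tilde K_\mu$ of \cite{La2}.

When $e=0$, (\ref{hom}) gives $a+b\le k$, and
$$\theta^{-k}\alpha^a\beta^b=(1/\theta)^{k-a-b}(1-1/\theta)^b.$$
So $\tilde K_\mu$ has non-negative integer coefficients in $1/\theta$ and $1-1/\theta$, as in \cite[Conjecture 1.2]{La2}.
\end{Rem}

\subsection{Exponential coordinates and highest weight}
Until the end of the article, $\theta=1$.

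\begin{proof}[Proof of Corollary \ref{corexp}]
Substitute $x_i=A(e^{X_i}-1)$ in (\ref{defU}). Each $p_j(x)$ becomes a non-negative linear combination of the $p_i(X)$ with $i\ge j$. So the number of parts is preserved, and the $Q_\mu$ contribute with the required signs. The linear terms contribute
$$\sum_i\int_0^{x_i}\frac{\rho(s)}{A+s}\,ds=\sum_i\int_0^{X_i}\rho\big(A(e^s-1)\big)\,ds,$$
which has non-negative coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhciz}]
Let $a_1\ge\dots\ge a_N$ be the eigenvalues of $a$. Take $\lambda_i=\lfloor a_i/\varepsilon\rfloor$ and $x=\varepsilon b$, and let $\varepsilon\to0$. By the formulas of Weyl and Harish-Chandra, $F$ tends to the integral, locally uniformly in the complex eigenvalues of $b$. The formula for $G$ shows that $\varepsilon^jR_j\to R_j(a)$.

So only the terms of weight $k=|\mu|$ in $\Sigma'_\mu(\lambda;N)$ survive. They are multiplied by $N^{l(\mu)-2}$ when we divide by $N^2$ and pass from $p_\mu$ to $\hat p_\mu$. The term $L_k$ gives $H_{(k),0}=R_k$. For the terms of $Q_\mu$, the factor $\beta$ is absent, and (\ref{hom}) shows that the exponent of $A$ is $l(\mu)-2+2g$ for an integer $g\ge0$.
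\end{proof}

\subsection{Low degrees}
We have
\begin{gather*}
\cN y=q_1,\qquad\cN q_1=y,\qquad\cN y^2=yq_1+q_2,\\
\cN(yq_1)=y^2+q_1^2,\qquad\cN q_2=2y^2,\qquad\cN q_1^2=2yq_1.
\end{gather*}
Solving (\ref{E}) in degrees $1$ and $2$ gives $D_2\Phi^{(1)}=u(y+Aq_1)$ and
$$D_3\Phi^{(2)}=u^2(y^2+2Ayq_1+Aq_2+2A^2q_1^2)+u(2Ay^2+yq_1+2A^2q_2+Aq_1^2).$$
From $(A+y)\Xi=[u^0]\cX\Phi-\rho(y)$ we get $D_2\Xi^{(1)}=R_2(Ay+q_1)$ and
\begin{align*}
D_3\Xi^{(2)}={}&R_2\big((1+4A^2)y^2+4Ayq_1+2Aq_2+q_1^2\big)\\
&+R_3\big((5A-4A^3)y^2+2yq_1+q_2+2Aq_1^2\big).
\end{align*}
The examples in the introduction follow from (\ref{defQ}).

\subsection{Degrees larger than $N$}\label{range}
In degree $k>N$, the expansion becomes unique again if one uses only $p_1,\dots,p_N$ and $R_1,\dots,R_N$. The sign rule can then fail, even for the HCIZ integral.

Take $N=3$ and $a,b$ traceless, and put $Z=\Tr(aWbW^*)$ with $W$ Haar distributed. By symmetry in $a$ and $b$,
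$$\mathbb E Z^6=c_1\,p_2(a)^3p_2(b)^3+c_2\,p_3(a)^2p_3(b)^2+c_3\big(p_2(a)^3p_3(b)^2+p_3(a)^2p_2(b)^3\big).$$
For $a=b=\mathrm{diag}(1,0,-1)$, Harish-Chandra's formula gives $\mathbb Ee^{sZ}=(\sinh2s-2\sinh s)/s^3$. Hence $64c_1=85/84$.

For $a=\mathrm{diag}(2,-1,-1)$, the variable $Z/3$ is a uniformly random convex combination of the eigenvalues of $b$. So
$$\mathbb EZ^6=\frac{3^6}{28}\,h_6(b)=\frac{3^6}{28}\Big(\frac{p_2(b)^3}8+\frac{p_3(b)^2}9\Big).$$
Thus $216c_1+36c_3=729/224$, and $c_3=-1/224$.

Products of lower moments contain no term $p_3(a)^2p_2(b)^3$, and $R_3(a)=p_3(a)/3$. So the coefficient of $R_3(a)^2p_2(b)^3$ in $\log\mathbb Ee^{3Z}$ is negative, although $l(\mu)=3$.

\end{document}
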